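\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\OM}{\Omega}
\newcommand{\smoo}{\mathcal{C}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Df}{\mathsf{D}}
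\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Finite type and holomorphic homogeneous regularity]{Pseudoconvex domains of finite type in $\C^2$\\ are holomorphic homogeneous regular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the squeezing function of every smoothly bounded pseudoconvex domain of finite type in $\C^2$ is bounded away from zero. The same holds for finite-type domains in $\C^n$ that have Levi corank at most one or are locally convexifiable, and for $\smoo^1$-smooth domains that are locally strictly convexifiable. The hypotheses on the boundary points are local, whereas an earlier theorem of Bharali requires a global convexifying map at each weakly pseudoconvex point. An example shows that the theorem in $\C^2$ can fail if a single point has infinite type. We also show that the Kohn--Nirenberg domains are biholomorphic to bounded domains.
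\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{S:intro}

This paper is about lower bounds for the squeezing function near weakly pseudoconvex points. Let $D\subset\C^n$ be a bounded domain and let $q\in D$. Following Deng--Guan--Zhang \cite{DGZ12}, we write $s_D(q)$ for the supremum of those $r>0$ for which there is an injective holomorphic map $F:D\to\C^n$ with
\[
 F(q)=0\quad\text{and}\quad B^n(0,r)\subset F(D)\subset B^n(0,1).
\]
One calls $D$ \emph{holomorphic homogeneous regular} if $\inf_D s_D>0$. The notion is due to Liu--Sun--Yau \cite{LSY} and Yeung \cite{Ye}. It implies, among other things, that the Carath\'eodory, Kobayashi, Bergman and K\"ahler--Einstein metrics of $D$ are comparable.

The property is known for convex domains \cite{Fr,KZ}, for $\C$-convex domains \cite{NA} (with explicit bounds in \cite{BN}), and for strongly pseudoconvex domains \cite{DGZ16,DFW,KZ}; see also \cite{BBG}. Our starting point is the following theorem.

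\begin{result}[Bharali, {\cite[Theorem~1.7]{Bh}}]\label{R:Bh}
Let $D\subset\C^n$ be a bounded domain with $\smoo^1$-smooth boundary. Suppose that each $p\in\bdy D$ that is not strongly pseudoconvex admits a biholomorphic map $\Psi$ of $D$ into $\C^n$, continuous on $D\cup\{p\}$, such that
\begin{itemize}[leftmargin=24pt]
 \item near $\Psi(p)$, the domain $\Psi(D)$ is convex and has $\smoo^1$-smooth strictly convex boundary;
 \item the real tangent hyperplane at $\Psi(p)$ meets $\ov{\Psi(D)}$ only at $\Psi(p)$.
\end{itemize}
Then $D$ is holomorphic homogeneous regular.
\end{result}

The hypothesis asks for convexity near $\Psi(p)$, and it asks that the map and the supporting hyperplane be global. We address both requirements.

\subsection{Domains of finite type in $\boldsymbol{\C^2}$}
A point of finite type in $\C^2$ need not have even a local holomorphic support function, as Kohn--Nirenberg \cite{KN} showed. Supporting hyperplanes, on which the proofs for convex domains and of Result~\ref{R:Bh} depend, then exist in no local coordinate system. Our main theorem says that they are not needed.

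\begin{theorem}\label{T:C2}
Every bounded pseudoconvex domain in $\C^2$ with $\smoo^\infty$-smooth boundary of finite type is holomorphic homogeneous regular.
\end{theorem}

Neither the type nor the dimension hypothesis can be dropped. Example~\ref{Ex:inf} gives a smoothly bounded pseudoconvex domain in $\C^2$, strongly pseudoconvex except at one point, with $\inf s_D=0$. In $\C^3$, a theorem of Forn{\ae}ss--Rong \cite[Theorem~1]{FR} shows that $\inf s_D=0$ for the finite-type domain
\begin{equation}\label{E:FR}
 \{|z_1z_2|^2+|z_1|^{10}+|z_2|^{10}+|z_3|^2<1\}.
\end{equation}
Much of the recent work at finite-type points, such as \cite{Ni,Qi}, concerns the different question of when $s_D$, or a localised version of it, tends to $1$.

\subsection{Local hypotheses in $\boldsymbol{\C^n}$}
To state what is true in all dimensions we need a definition.

\begin{definition}\label{D:cvx}
Let $D\subset \C^n$ be a domain whose boundary is $\smoo^1$-smooth near $p\in\bdy D$. We call $p$ \emph{convexifiable} if there is an injective holomorphic map $\Phi:V\to\C^n$, defined on a neighbourhood $V$ of $p$, such that $\Phi(D\cap V)$ is convex. We call $p$ \emph{strictly convexifiable} if $\Phi$ and $V$ can be so chosen that, in addition, the \emph{complex} tangent hyperplane at $\Phi(p)$ meets $\ov{\Phi(D\cap V)}$ only at $\Phi(p)$.
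\end{definition}

Strongly pseudoconvex points are strictly convexifiable, and so are many points of infinite type. ``Finite type'' is always meant in the sense of D'Angelo.

\begin{theorem}\label{T:global}
A bounded domain $D\subset\C^n$, $n\geq2$, is holomorphic homogeneous regular in each of the following cases.
\begin{enumerate}[leftmargin=27pt, label=$(\alph*)$]
 \item $D$ is pseudoconvex, $\bdy D$ is $\smoo^\infty$-smooth, and each $p\in\bdy D$ has at least one of these properties:
 \begin{enumerate}[label=$(\roman*)$]
  \item $p$ is of finite type and the Levi form at $p$ has at least $n-2$ positive eigenvalues;
  \item $p$ is of finite type and convexifiable;
  \item $p$ is strictly convexifiable.
 \end{enumerate}
 \item $\bdy D$ is $\smoo^1$-smooth and each $p\in\bdy D$ is strictly convexifiable.
\end{enumerate}
\end{theorem}

In view of \eqref{E:FR}, the number $n-2$ cannot be replaced by $n-3$. Both theorems follow from a statement about one boundary point.

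\begin{theorem}\label{T:point}
Let $G\subset\C^n$, $n\geq2$, be a bounded domain and let $p\in\bdy G$. Assume one of the following.
\begin{enumerate}[leftmargin=27pt, label=$(\alph*)$]
 \item $G$ is pseudoconvex, $\bdy G$ is $\smoo^\infty$-smooth, and $p$ has property $(i)$.
 \item $G$ is pseudoconvex, $\bdy G$ is $\smoo^\infty$-smooth, and $p$ has property $(ii)$ or $(iii)$.
 \item $\ov G$ has a basis of Stein neighbourhoods, and $p$ has property $(iii)$.
\end{enumerate}
If $\OM\subset G$ is any domain that coincides with $G$ near $p$, then $\liminf_{\OM\ni q\to p}s_\OM(q)>0$.
\end{theorem}

\begin{remark}
The estimate proved in \cite{Bh} at the points $p$ of Result~\ref{R:Bh} is a special case of part~$(c)$. Take $\OM=\Psi(D)$, understood to be bounded as in the proof given there, and let $G$ be its convex hull. By \cite[Lemma~3.3]{Bh}, the tangent hyperplanes at all boundary points close to $\Psi(p)$ support $\OM$. Hence $G$ and $\OM$ coincide near $\Psi(p)$. For the strongly pseudoconvex points, \cite{Bh} appeals to \cite{KZ}; Theorem~\ref{T:point} covers these if $D$ is smoothly bounded and pseudoconvex or if $\ov D$ has a basis of Stein neighbourhoods.
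\end{remark}

\subsection{Bounded realisations of model domains}
Our key tool, Proposition~\ref{P:model}, is a holomorphic function $L(z,u)$ on a homogeneous model domain that behaves like $\log(|z|^k+|u|)$ and for which $\lambda u+L(z,u)$ is univalent in $u$ for \emph{every} $\lambda\geq0$. We add to the normal coordinate $u$ a small multiple of one such function for each scale at which the boundary changes shape. The resulting embedding draws the part of the domain near $p$ out into a long finger, whose tip an exponential map then magnifies. The idea of drawing out a finger along a ray comes from the exposing theorem of Diederich--Forn{\ae}ss--Wold \cite{DFW}, who carry it out by other means.

The function $L$ also answers a question recorded by Ahn--Gaussier--Kim \cite{AGK}, namely whether the Kohn--Nirenberg domains are biholomorphic to bounded domains.

\begin{theorem}\label{T:model}
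If $P$ is a subharmonic, non-harmonic real polynomial on $\C$, then $\{(z,u)\in\C^2:\re u>P(z)\}$ is biholomorphic to a bounded domain in $\C^2$.
\end{theorem}

\section{An example}\label{S:example}

\subsection{Common notations}
\begin{enumerate}[leftmargin=27pt]
 \item $\|\cdot\|$ is the Euclidean norm, $B^n(a,r)$ is an open Euclidean ball, and $\Log$ is the principal logarithm. Fractional powers are principal.
 \item Many objects will depend on an index $\nu$, which we often suppress. Assertions about them are made for all large $\nu$, and we pass to subsequences without relabelling.
 \item The positive constants $c$ and $C$, and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$, depend neither on $\nu$ nor on the points considered.
\end{enumerate}

\subsection{One point of infinite type}
The next example places finite versions of Sibony's construction \cite{Si75} along a sequence that converges to a boundary point.

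\begin{example}\label{Ex:inf}
There is a bounded pseudoconvex domain $D\subset\C^2$ with $\smoo^\infty$-smooth boundary, strongly pseudoconvex except at one point, such that $\inf_Ds_D=0$.
\end{example}

Fix a smooth radial subharmonic function $\lambda$ on $\C$ that equals $\log|Z|$ for $|Z|\geq1$. Then $\lambda\geq\log|Z|$ and $\beta:=\lambda-\lambda(0)\geq0$. For $N\geq1$ put
\[
 \psi_N(Z):=\beta(Z)+\frac1N\sum_{\omega^N=1}\Big(\lambda\Big(\frac{Z-\omega}{\eps_N}\Big)+\log\eps_N\Big),
\]
where $\eps_N\in(0,1/2)$ is so small that $\psi_N\leq-N$ at the $N$-th roots of unity. This function is subharmonic, is harmonic for $|Z|>2$, and vanishes at $0$. Moreover $\psi_N\geq-1$ for $|Z|\leq1/2$, and $\psi_N\leq A$ for $|Z|\leq2$, with $A>0$ independent of $N$.

Let $Z_N:=10(2^Nz-1)$. The discs $\Delta_N:=\{z:|Z_N|<3\}$ are disjoint. Put
\[
 \phi(z):=\sum_{N\geq1}\delta_N\big(\psi_N(Z_N)-\psi_N(-10)\big).
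\]
We choose the $\delta_N>0$ so small that $N\delta_N\to0$, the series converges in $\smoo^\infty$, and the sup-norms of the gradients of its terms have sum at most $1$. Then $|\phi(z)|\leq|z|$. On $\Delta_N$ we have $\phi=\delta_N\psi_N(Z_N)+\re g_N$, with $g_N$ holomorphic and $\sup_{\Delta_N}|g_N|\to0$. On $\Delta_N\times\C$ we use the coordinates $Z_N$ and $U_N:=(u-g_N(z))/\delta_N$.

The compact sets $K_N:=\{|Z_N|\leq2,\ |U_N-A-3|\leq N\}$ shrink to the origin. So there is a smooth function $\chi$ on $[0,\infty)$, flat at $0$ and with $\chi''>0$ elsewhere, such that $\chi(\|x\|^2)\leq\delta_N$ on $K_N$ for all $N$; here $x=(z,u)$. Put
\[
 \rho(x):=-\re u+\phi(z)+t\chi(\|x\|^2).
\]
By Sard's theorem we can choose $t\in(0,1)$ so that $d\rho\neq0$ on $\{\rho=0\}$. The set $\{\rho<0\}$ is bounded, and $\rho$ is strictly plurisubharmonic off the origin. Let $D$ be the component with $0$ in its boundary, and let $q_N$ be the point $Z_N=0$, $U_N=A+3$.

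For large $N$, the domain $D$ contains the sets
\[
 \{|Z_N|\leq2,\ |U_N-A-3|\leq1\}\quad\text{and}\quad\{Z_N^N=1,\ |U_N-A-3|\leq N\}.
\]
Let $f\in\hol(D)$ with $|f|\leq1$, and write $\partial f/\partial U_N=\sum c_iZ_N^i$ along $U_N=A+3$. Cauchy's estimates on the first set give $|c_i|\leq2^{-i}$. On the second they give, after averaging over the roots of unity, $|\sum_i c_{iN}|\leq1/N$. Hence
\begin{equation}\label{E:car}
 |(\partial f/\partial U_N)(q_N)|=|c_0|\leq2/N.
\end{equation}

Next let $\gamma$ be a holomorphic map of the unit disc into $D$ with $\gamma(0)=q_N$. The function $\rho-\delta_N\beta(Z_N)$ is plurisubharmonic and is at least $-(A+3)\delta_N$ at $q_N$. Therefore the circular means of the non-negative subharmonic function $\beta(Z_N\circ\gamma)$ are at most $A+3$. This bounds $Z_N\circ\gamma$ on the disc of radius $1/2$. By Schwarz's lemma, $|Z_N\circ\gamma|\leq1/2$ on a disc whose radius is independent of $N$ and $\gamma$. There $\re U_N\circ\gamma>-1$, so $|(U_N\circ\gamma)'(0)|\leq C$ with $C$ independent of $N$ and $\gamma$.

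Finally, let $F$ be an embedding with $F(q_N)=0$ and $B^2(0,r)\subset F(D)\subset B^2(0,1)$. By \eqref{E:car}, the vector $w:=(\partial F/\partial U_N)(q_N)$ has length at most $2/N$. The disc $\gamma(\zeta)=F^{-1}(r\zeta w/\|w\|)$ has $(U_N\circ\gamma)'(0)=r/\|w\|$. Thus $s_D(q_N)\leq2C/N$.\hfill$\blacktriangleleft$

\section{Analytical preliminaries}\label{S:prelim}

We first reduce lower bounds for $s_\OM$ to lower bounds for a Jacobian.

\begin{lemma}\label{L:crit}
Let $\OM\subset\C^n$ be a bounded domain. Let $F_\nu:\OM\to B^n(0,C)$ be injective holomorphic maps, and let $\iota_\nu:B^n(0,c)\to\OM$ be holomorphic maps with $|\det(F_\nu\circ\iota_\nu)'(0)|\geq c$. Then $s_\OM(\iota_\nu(0))\gtrsim1$.
\end{lemma}
\begin{proof}
Cauchy's estimates bound the first and second derivatives of $F_\nu\circ\iota_\nu$ near $0$, and hence also the inverse of its derivative at $0$. By the inverse function theorem, $F_\nu(\OM)$ contains a ball of fixed radius about $F_\nu(\iota_\nu(0))$.
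\end{proof}

The next lemma, and the idea of its proof, are from \cite[Lemma~3.1]{DFW}. We give the argument because the statement there is for convexifiable points. In all cases of Theorem~\ref{T:point}, the set $\C^n\setminus\ov G$ is connected, by the Hartogs phenomenon.

\begin{lemma}\label{L:ray}
Let $G\subset\C^n$, $n\geq2$, be a bounded domain with $\C^n\setminus\ov G$ connected, and let $\bdy G$ be $\smoo^1$-smooth near $p$. Write points as $(y,u)\in\C^{n-1}\times\C$. After an automorphism of $\C^n$, we have $p=0$, the domain is given near $0$ by $\re u>\varphi(y,\im u)$ with $\varphi(0)=0$ and $d\varphi(0)=0$, and
\begin{equation}\label{E:ray}
 (0,t)\notin\ov G\quad\text{for all }t<0.
\end{equation}
\end{lemma}
\begin{proof}
An affine map achieves everything except \eqref{E:ray}. Let $B\supset\ov G$ be a closed ball. Choose a real-analytic embedded arc $\gamma:[-1,0]\to\C^n$ with $\gamma(0)=0$, $\gamma'(0)=(0,1)$, $\gamma(-1)\notin B$, and $\gamma(t)\notin\ov G$ for $t<0$. The map $(0,t)\mapsto\gamma(t)$ extends to a biholomorphic map $\psi$ near $\{0\}\times[-1,0]$ with $\psi'(0)=I$.

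The arc is polynomially convex \cite{St}, so $\psi$ maps thin convex neighbourhoods of the segment onto Runge domains. By \cite{AL}, a biholomorphic map of a convex domain onto a Runge domain is a limit of automorphisms. Correcting by an affine map close to the identity, we obtain an automorphism $\psi_1$, tangent to the identity at $0$, such that $K:=\psi_1^{-1}(\ov G)$ misses $\{0\}\times[-1,0)$ and $\psi_1^{-1}(B)$ misses $(0,-1)$.

As $\psi_1^{-1}(B)$ is polynomially convex, its complement in the hyperplane $\{u=-1\}$ is connected. Hence there is a continuous map $a:(-\infty,0]\to\C^{n-1}$, vanishing on $[-1,0]$, with $(a(t),t)\notin K$ for all $t<0$: let $a$ run quickly along a path in that complement until $\|a\|$ is large, and then stay constant. Let $K\subset\{|u|<R\}$. If a polynomial map $b$ is close enough to $a(t)/t^2$ on $[-R,0]$, then $(t^2b(t),t)\notin K$ for all $t<0$. Now follow $\psi_1^{-1}$ by the shear $(y,u)\mapsto(y-u^2b(u),u)$.
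\end{proof}

\begin{lemma}\label{L:sector}
There is an absolute constant $C_0$ with the following property. If $0\leq\eps\leq\pi/4$, and $v\neq v'$ satisfy $|\im v|,|\im v'|\leq\pi/2+\eps$, then $\beta:=(e^v-e^{v'})/(v-v')$ satisfies
\[
 0<|\beta|\leq\max(|e^v|,|e^{v'}|)\quad\text{and}\quad\re\beta\geq-C_0\eps|\beta|.
\]
\end{lemma}
\begin{proof}
The number $\beta$ is the mean of $\exp$ over $[v,v']$. Let $\beta^*$ be the mean of $|\exp|$, so that $\re\beta\geq-\eps\beta^*$. The ratio $|\beta|/\beta^*$ depends only on $a=v-v'$. It is continuous and positive for $|\im a|\leq3\pi/2$, and tends to $1$ as $\re a\to\pm\infty$. So it is bounded below.
\end{proof}

We use two standard theorems on the $\dbar$-equation.

\begin{result}[H\"ormander, {\cite[Theorem~4.4.2]{Ho}}]\label{R:Ho}
If $T\subset\C^n$ is open and pseudoconvex and $\omega$ is a $\dbar$-closed $(0,1)$-form in $L^2(T)$, then $\dbar w=\omega$ has a solution with $\int_T|w|^2(1+\|x\|^2)^{-2}\leq\int_T|\omega|^2$.
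\end{result}

\begin{result}[Kohn, \cite{Ko}]\label{R:Ko}
Let $G$ be a bounded pseudoconvex domain with $\smoo^\infty$-smooth boundary, and let $l\geq0$ be an integer. For every $\dbar$-closed $(0,1)$-form $\omega$ in the Sobolev space $W^l(G)$, the equation $\dbar w=\omega$ has a solution with $\|w\|_{W^l}\leq C(G,l)\|\omega\|_{W^l}$.
\end{result}

Recall that $W^{n+2}(G)$ is a Banach algebra that embeds in $\smoo^1(\ov G)$. Recall also the following consequence of the Bochner--Martinelli formula: if $B=B^n(x,\varrho)$ with $\varrho\leq1$, then
\begin{equation}\label{E:interior}
 \|\nabla^lw(x)\|\leq C_l\,\varrho^{-n-l}\big(\|w\|_{L^2(B)}+\|\dbar w\|_{\smoo^l(B)}\big).
\end{equation}

The last result is needed only for points with property $(ii)$. If $\xi$ is a $\smoo^1$-smooth boundary point with inward unit normal $n_\xi$, write $l_\xi:=\langle\,\cdot-\xi,n_\xi\rangle$.

\begin{result}[Diederich--Forn{\ae}ss \cite{DF}; see {\cite[Theorem~2.1]{DFW}}]\label{R:DF}
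Let $\mathcal K$ be a convex domain whose boundary is $\smoo^\infty$-smooth and of finite type near $0\in\bdy\mathcal K$. There are a neighbourhood $U$ of $0$, constants $c,m>0$, and entire functions $S_\xi$ depending smoothly on $\xi\in\bdy\mathcal K\cap U$, such that $S_\xi=l_\xi+O(\|\cdot-\xi\|^2)$ at $\xi$ and $\re S_\xi\geq c\|\cdot-\xi\|^m$ on $\mathcal K\cap U$.
\end{result}

\section{A logarithm on the model domains, and the proof of Theorem~\ref{T:model}}\label{S:model}

Let $H$ be a subharmonic, non-harmonic real polynomial on $\C$ that is homogeneous of degree $k$. For $0\leq\eta<1$ write
\[
 [z,u]:=|z|^k+|u|,\qquad\Gamma_\eta:=\{(z,u)\in\C^2\setminus\{0\}:\re u\geq H(z)-\eta[z,u]\}.
\]
The set $\Gamma_\eta$ is invariant under the dilations $(z,u)\mapsto(tz,t^ku)$, $t>0$, and is compact modulo them.

\begin{proposition}\label{P:model}
There exist $\eta,\kappa>0$ and a function $L$, holomorphic near $\Gamma_\eta$, such that:
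\begin{enumerate}[leftmargin=27pt, label=$(\alph*)$]
 \item $L(tz,t^ku)=L(z,u)+k\log t$ for $t>0$, and $L(0,u)=\Log u$;
 \item for all $(z,u),(z,u')\in\Gamma_\eta$ and all $\lambda\geq0$,
 \[
  \big|\lambda(u-u')+L(z,u)-L(z,u')\big|\geq\kappa|u-u'|\Big(\lambda+\frac1{[z,u]+[z,u']}\Big).
 \]
\end{enumerate}
\end{proposition}

By $(a)$, the function $L-\log[z,u]$ is bounded on $\Gamma_\eta$, and $[z,u]\,\|\nabla L\|$ is bounded on bounded subsets of $\Gamma_\eta$.

The bumping in Step~1 below, and the use of a Riemann surface spread over the plane of $u/z^k$, go back to the construction of peak functions by Bedford--Forn{\ae}ss \cite{BF}. The additional point here is that the Riemann map of this surface yields $(b)$.

\begin{proof}
\textbf{Step 1.} \emph{A Riemann surface.}
The function $g_0(\theta):=H(e^{i\theta})$ satisfies $\ddot g_0+k^2g_0\geq0$, with finitely many zeros modulo $2\pi$. Choose a trigonometric polynomial $b>0$ with $\ddot b+k^2b<0$ at these zeros. Subtracting a small multiple of $b$ from $g_0$ gives a trigonometric polynomial $g$ with
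\[
 g<g_0\quad\text{and}\quad K:=\ddot g+k^2g>0.
\]
Write $\omega_0:=g-i\dot g/k$. On $\Sigma:=\R\times[0,\infty)$ define
\[
 \xi(\alpha,s):=e^{-ik\alpha}\big(s+\omega_0(\alpha)\big).
\]
Then $\partial_s\xi=e^{-ik\alpha}$ and $\partial_\alpha\xi=-ie^{-ik\alpha}(ks+K/k)$. So $\xi$ is a local diffeomorphism. We give $\Sigma$ the complex structure in which $\xi$ is a local coordinate; primes on functions on $\Sigma$ denote $d/d\xi$.

Let $\Sigma_0$ be the quotient of $\Sigma$ by $\alpha\mapsto\alpha+2\pi$. For large $R$, the set $\{|\xi|>R\}\subset\Sigma_0$ is an annulus of the form $\{s>s_R(\alpha)\}$. On it, $\omega:=e^{i\alpha}(s+\omega_0(\alpha))^{-1/k}$ satisfies $\omega^{-k}=\xi$. Thus $\omega$ is a proper local biholomorphism onto a punctured disc. It has winding number one along $s=\text{const}$, so it is biholomorphic. Adding the point $\omega=0$ turns $\Sigma_0$ into a compact, simply connected Riemann surface with real-analytic boundary.

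Let $\sigma$ map this surface conformally onto the closed unit disc, sending the added point to $0$. Let $h$ be a branch of $-k\log\sigma$ on $\Sigma$. Then $h$ is holomorphic up to the boundary, $h'\neq0$, and $\re h\geq0$ with equality on $\bdy\Sigma$. Also $h(\alpha+2\pi,s)=h(\alpha,s)-2\pi ik$, and for $|\xi|>R$,
\begin{equation}\label{E:end}
 h=-ik\alpha+\Log(s+\omega_0(\alpha))+\psi(\omega),
\end{equation}
with $\psi$ holomorphic near $0$.
\smallskip

\textbf{Step 2.} \emph{The function $\Theta:=-h''/(h')^2$ has positive real part.}
It is well defined on $\Sigma_0$, and by \eqref{E:end} it tends to $1$ at the added point. So it suffices to consider the boundary. Put $\gamma(\alpha):=\xi(\alpha,0)$. On $\bdy\Sigma$ we have $\partial_\alpha\re h=0$ and $\partial_s\re h\geq0$, whence
\begin{equation}\label{E:bdry}
 h'=|h'|e^{ik\alpha},\qquad h'\dot\gamma=-i|h'|K/k.
\end{equation}
Since $\ddot\gamma/\dot\gamma=-ik+\dot K/K$, a second differentiation gives
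\[
 0=\re(h''\dot\gamma^2)+\re(h'\ddot\gamma)=|h'\dot\gamma|^2\re\Theta-|h'|K.
\]
Thus $\re\Theta>0$ on $\bdy\Sigma$.
\smallskip

\textbf{Step 3.} \emph{The definition of $L$.}
Given $\xi_0\in\C$, let $F(\alpha):=\re(\xi_0e^{ik\alpha})-g(\alpha)$, so that $\ddot F+k^2F=-K<0$. Suppose $F(\theta)\geq0$. On the component of $\{F\geq0\}$ containing $\theta$ we have $\ddot F<0$. By periodicity this component is a compact interval, possibly a point, and it contains exactly one critical point $\alpha$ of $F$. With $s:=F(\alpha)\geq 0$ we have $\xi(\alpha,s)=\xi_0$. We call $(\alpha,s)$ the \emph{lift} of $(\theta,\xi_0)$. The formula
\[
 F(\tau)=s\cos k(\tau-\alpha)-\frac1k\int_\alpha^\tau K(t)\sin k(\tau-t)\,dt
\]
shows that $F(\alpha\pm\pi/2k)<0$, so $k|\theta-\alpha|<\pi/2$. The lift depends continuously on $(\theta,\xi_0)$. Indeed, after a small perturbation, $F$ is still strictly concave near the interval between $\theta$ and $\alpha$, and has a critical point close to $\alpha$.

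Let $\mathcal M$ be the domain $\{\re u>|z|^kg(\theta)\}$, where $z=|z|e^{i\theta}$. For $(z,u)\in\mathcal M$ with $z\neq0$, let $(\alpha,s)$ be the lift of $(\theta,u/z^k)$, and put
\[
 L(z,u):=k(\log|z|+i\theta)+h(\alpha,s)-\psi(0).
\]
This is independent of the choice of $\theta$, is holomorphic, and has the required homogeneity. If $|u|/|z|^k$ is large, then so is $s$. In that case $k\log|z|+ik(\theta-\alpha)+\Log(s+\omega_0(\alpha))$ is a logarithm of $u$ with imaginary part in $(-\pi,\pi)$, and \eqref{E:end} becomes
\[
 L(z,u)=\Log u+\psi(zu^{-1/k})-\psi(0).
\]
For large $R'$, this formula extends $L$ holomorphically to $\mathcal M\cup\{|u|>R'|z|^k,\ u\notin(-\infty,0]\}$. That open set is invariant under the dilations and contains $\Gamma_0$, so it contains $\Gamma_\eta$ for small $\eta$. This proves $(a)$.
\smallskip

\textbf{Step 4.} \emph{A positivity property.}
Put $u_0(z):=|z|^k\omega_0(\theta)=z^k\gamma(\theta)$, with $u_0(0):=0$, and
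\[
 A(z,u):=(u-u_0(z))\,\partial_uL(z,u).
\]
We claim that $\re A>0$ on $\Gamma_0$. If $z=0$, then $A=1$. Otherwise $w:=(u-u_0(z))/z^k$ satisfies $\re(we^{ik\theta})>0$. The lifts of $(\theta,\gamma(\theta)+tw)$, $0\leq t\leq1$, form a path in $\Sigma$ starting at $(\theta,0)$. Along this path put $a(t):=\re(h'w)$. By \eqref{E:bdry}, $a(0)>0$. At any zero of $a$, the number $h'w$ is purely imaginary, so
\[
 \dot a=\re(h''w^2)=|h'w|^2\re\Theta>0.
\]
Hence $a$ has no first zero, and $\re A(z,u)=a(1)>0$.

As $A$ is continuous and invariant under the dilations, there are $\eta_1,c_1,C_1>0$ such that $\re A\geq c_1$ and $|A|\leq C_1$ on $\Gamma_{\eta_1}$.
\smallskip

\textbf{Step 5.} \emph{The proof of $(b)$.}
We use the classical Noshiro--Warschawski argument in the variable $\log(u-u_0)$. On $\Gamma_0$ we have $\re(u-u_0(z))\geq c|z|^k$ and $|u-u_0(z)|\approx[z,u]$. The set
\[
 V_z:=\{\Log(u-u_0(z)):(z,u)\in\Gamma_0\}
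\]
is convex. Indeed, it is the strip $|\im v|\leq\pi/2$ if $z=0$, and otherwise it is the part of that strip where $\re v+\log\cos\im v$ is at least a certain constant.

Let $V_z^\eps$ be the $\eps$-neighbourhood of $V_z$, which is also convex. Fix $\eps\in(0,\pi/4)$ so small that $4C_0C_1\eps\leq c_1$ and that $(z,u_0(z)+e^v)\in\Gamma_{\eta_1}$ for all $z$ and all $v\in V_z^\eps$. If $(z,u)\in\Gamma_\eta$, then $(z,u+\eta[z,u])\in\Gamma_0$. So, for small $\eta$, every $(z,u)\in\Gamma_\eta$ has $u=u_0(z)+e^v$ with $v\in V_z^\eps$.

Let $v,v'$ correspond to $u\neq u'$. Let $\beta$ be as in Lemma~\ref{L:sector}, and let $A^*$ be the mean of $A$ over $[v,v']$. Then
\[
 \lambda(u-u')+L(z,u)-L(z,u')=(u-u')\,\frac{\lambda\beta+A^*}{\beta}.
\]
If $\lambda|\beta|\geq2C_1$, then $|\lambda\beta+A^*|\geq\lambda|\beta|/2$. Otherwise $\re(\lambda\beta+A^*)\geq c_1-2C_0C_1\eps\geq c_1/2$. In both cases $|\lambda\beta+A^*|\gtrsim1+\lambda|\beta|$. Since $|\beta|\lesssim[z,u]+[z,u']$, we obtain $(b)$.
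\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:model}]
After a shear, $P$ has no harmonic terms. Apply Proposition~\ref{P:model} to its part $H$ of top degree. For a large constant $A$ we have $P+A\geq H-\eta|z|^k+1$. So on the given domain $(z,u+A)\in\Gamma_\eta$ and $[z,u+A]\gtrsim1+|z|^k$. Put $f:=L(z,u+A)$, and choose $c>0$ with $c\sup|\im f|<\pi$. The map $(ze^{-f},e^{-cf})$ is bounded. Its value determines $f$, then $z$, and then $u$, by $(b)$ with $\lambda=0$.
\end{proof}

\section{The proof of Theorem~\ref{T:point}-$(a)$}\label{S:finite}

Let $q_\nu\to p$ in $\OM$. It suffices to bound $s_\OM(q_\nu)$ from below along a subsequence.

\subsection{Normal forms}
The normalisation in this subsection is of a familiar kind; see \cite{Ca,BP,Ch}. Apply Lemma~\ref{L:ray}. Write $x=(z,\zeta,u)\in\C\times\C^{n-2}\times\C$ and $v=\im u$; the variable $\zeta$ is absent if $n=2$. After a linear change of $(z,\zeta)$, the Levi form at $0$ is positive definite in $\zeta$. Let $m\geq2$ be an integer not less than the type of $p$, and let $d_\nu:=\dist(q_\nu,\bdy G)$.

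There are affine unitary maps, tending to the identity, that take the boundary point nearest to $q_\nu$ to $0$ and take $q_\nu$ to $(0,0,d_\nu)$. Near $0$ the domain is then a region $\re u>\varphi_\nu(z,\zeta,v)$. A linear change of $\zeta$ makes the Hermitian quadratic part of $\varphi_\nu(0,\zeta,0)$ equal to $\|\zeta\|^2$. Next, for $l=2,\dots,m+1$ in turn, we do the following:
\begin{itemize}[leftmargin=24pt]
 \item remove the terms $\zeta_i\ov z^{\,l-1}$ and their conjugates, by adding to $\zeta$ a vector multiple of $z^{l-1}$;
 \item remove the pluriharmonic terms of degree $l$ in $(z,\zeta)$, by adding to $u$ a homogeneous holomorphic polynomial in $(z,\zeta)$.
\end{itemize}
These substitutions fix the $u$-axis pointwise and do not affect terms of degree less than $l$.

We obtain polynomial automorphisms $\Phi_\nu$ that converge, together with their inverses. The limit $\Phi_\infty$ fixes the $u$-axis pointwise, so $\Phi_\infty(G)$ satisfies \eqref{E:ray}. In a fixed ball $B^n(0,5b)$, the domain $G_\nu:=\Phi_\nu(G)$ is given by $\re u>\varphi_\nu(z,\zeta,v)$, and Taylor's formula gives
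\begin{equation}\label{E:normal}
 \varphi_\nu=P_\nu(z)+\|\zeta\|^2+\re\big(\zeta\cdot Q_\nu(z)\big)+\sum\nolimits_{\mathfrak m}a_{\nu,\mathfrak m}\,\mathfrak m .
\end{equation}
Here $P_\nu$ and the components of $Q_\nu$ are convergent sequences of polynomials in $z,\ov z$, of degree at most $m$ and without harmonic terms. The functions $a_{\nu,\mathfrak m}$ are bounded in $\smoo^2$. The monomials $\mathfrak m$, in the variables and their conjugates, are of three kinds:
\begin{itemize}[leftmargin=24pt]
 \item those of degree $m+1$ in $z$ alone;
 \item those of degree $3$ in $(z,\zeta)$ that have degree at least $2$ in $\zeta$;
 \item those of degree $2$ that are divisible by $v$.
\end{itemize}
By the choice of $m$, we have $\lim P_\nu\neq0$.

For a polynomial $P$, let $\|P\|_i$ be the supremum on the unit circle of the norm of its homogeneous part of degree $i$. Put
\[
 J(r):=\max_i\|P_\nu\|_i\,r^i,\qquad\mu(x):=J(|z|)+\|\zeta\|^2+|u|.
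\]
Then $J(r)\gtrsim r^m$ for $r\leq1$, and $\mu$ is uniformly Lipschitz on bounded sets.

Consider the rescaled functions
\begin{equation}\label{E:resc}
 \delta^{-1}\varphi_\nu(rZ,\sqrt\delta\,\Xi,\delta V),\qquad 0<r,\delta\leq1,\quad r^m\lesssim\delta.
\end{equation}
In them, each monomial $\mathfrak m$ acquires a factor $O(r+\sqrt\delta)$. Suppose that, along some sequence of triples $(\nu,r,\delta)$ with $r,\delta\to0$, we have $\delta^{-1}P_\nu(rZ)\to P$ and $\delta^{-1/2}Q_\nu(rZ)\to Q$. Then \eqref{E:resc} converges locally in $\smoo^2$ to $P+\|\Xi\|^2+\re(\Xi\cdot Q)$. The Levi condition passes to the limit, so this function is plurisubharmonic. In particular $\triangle P+\re(\Xi\cdot\triangle Q)\geq0$ for all $\Xi$. As $Q$ has no harmonic terms, we conclude that
\begin{equation}\label{E:limit}
 P\text{ is subharmonic and }Q=0.
\end{equation}

Let $I(r):=\max_i\|Q_\nu\|_i\,r^i$. Then $I(r)^2/J(r)\to0$ as $r\to0$, uniformly in $\nu$; otherwise the choice $\delta=I(r)^2$ would contradict \eqref{E:limit}. Together with \eqref{E:normal}, this gives
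\begin{equation}\label{E:star}
 \varphi_\nu=P_\nu(z)+\|\zeta\|^2+o(\mu(x))\quad\text{as }x\to0,\text{ uniformly in }\nu.
\end{equation}

\subsection{The scales}
We now separate the ranges in which different homogeneous parts of $P_\nu$ dominate, in the spirit of Forn{\ae}ss--Sibony \cite{FS}. We define numbers $r_j,\delta_j$, depending on $\nu$, such that $\delta_j\geq d_\nu$, $r_j^m\leq\delta_j\leq r_j^2$, and
\[
 P^j(Z):=\delta_j^{-1}P_\nu(r_jZ)
\]
has a non-zero limit as $\nu\to\infty$. Start with $r_0=\delta_0=1$.

Suppose $r_j$ and $\delta_j$ are defined. If $d_\nu/\delta_j\not\to0$, pass to a subsequence with $d_\nu\approx\delta_j$, put $N:=j$, and stop. Otherwise let $H_{j+1}$ be the non-zero homogeneous part of $\lim P^j$ of lowest degree, let $k=k_{j+1}$ be its degree, and put
\[
 t:=\max\Big\{(d_\nu/\delta_j)^{1/k},\ \max_{i<k}\|P^j\|_i^{1/(k-i)}\Big\},\qquad r_{j+1}:=tr_j,\qquad\delta_{j+1}:=t^k\delta_j.
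\]
Then $t\to0$ and $\|P^{j+1}\|_i=t^{i-k}\|P^j\|_i$. So a subsequence of $P^{j+1}$ converges to $H_{j+1}$ plus terms of lower degree. By \eqref{E:limit} this limit is subharmonic, and therefore so is $H_{j+1}$. If the terms of lower degree vanish, then $\delta_{j+1}=d_\nu$ for large $\nu$, and the process stops. Hence the degrees $k_j$ decrease strictly, and the process ends with some $N\geq1$. We have
\[
 \delta_j/\delta_{j-1}\to0\quad(1\leq j\leq N),\qquad\delta_N\approx d_\nu.
\]

Put $\mu_j:=\delta_j+\mu$ and $X_j(x):=(z/r_j,\ \zeta/\sqrt{\delta_j},\ u/\delta_j)$. Since $\lim P^j\neq0$,
\begin{equation}\label{E:gauge}
 \min(\|X_j\|,\|X_j\|^m)\lesssim\mu/\delta_j\lesssim\max(\|X_j\|,\|X_j\|^m).
\end{equation}
Let $L_j$, $\eta_j$, $\kappa_j$ be given by Proposition~\ref{P:model} for $H_j$. Write $\Gamma^j$ for the corresponding set $\Gamma_{\eta_j}$, and $[\,\cdot\,]_j$ for the corresponding gauge.

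\begin{lemma}\label{L:cone}
There are constants $\sigma\in(0,b)$, $a\in(0,1)$ and $A\geq1$ such that $\{\mu<a\}\subset B^n(0,b)$ and the following holds for $1\leq j\leq N$. On the set
\[
 W_j:=\{x:\mu<a\delta_{j-1},\ \re u>\varphi_\nu-\sigma\mu_j\},
\]
the point $Y_j(x):=\big(z/r_{j-1},\,(u+A\delta_j)/\delta_{j-1}\big)$ lies in $\Gamma^j$, and $[Y_j(x)]_j\approx\mu_j/\delta_{j-1}$.
\end{lemma}
\begin{proof}
Write $(Z,\Xi,U)=X_j(x)$, $k=k_j$ and $t=r_j/r_{j-1}$, so that $Y_j=(tZ,t^k(U+A))$. If $\mu<a\delta_{j-1}$, then $|tZ|^k\lesssim a$. Now $\|P^j\|_i\leq1$ for $i<k$, $\|P^j\|_i\lesssim t^{i-k}$ for $i>k$, and the part of degree $k$ tends to $H_j$. Hence
\[
 |Z|^k\lesssim J(|z|)/\delta_j\lesssim1+|Z|^k,
\]
with constants independent of $a$. Also, given $\sigma$, we have $|P^j(Z)-H_j(Z)|\leq\sigma|Z|^k+C_\sigma$ once $a$ is small. Take $a$ so small that, in addition, the error in \eqref{E:star} is at most $\sigma\mu$. Then on $W_j$,
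\[
 \re U\geq H_j(Z)+\|\Xi\|^2-C\sigma\big(|Z|^k+\|\Xi\|^2+|U|\big)-C'_\sigma,
\]
with $C$ independent of $\sigma$. Fix $\sigma$ with $C\sigma\leq\min(\eta_1,\dots,\eta_N,1/2)$, and fix $A\geq2C'_\sigma+2$. Since $|U|\leq|U+A|+A$, we get
\[
 \re(U+A)\geq H_j(Z)-\eta_j[Z,U+A]_j+\tfrac12\|\Xi\|^2+1.
\]
Thus $(Z,U+A)\in\Gamma^j$ and $1+\|\Xi\|^2\lesssim[Z,U+A]_j$. It follows that
\[
 [Z,U+A]_j\approx1+|Z|^k+\|\Xi\|^2+|U|\approx\mu_j/\delta_j.\qedhere
\]
\end{proof}

So $\ell_j:=L_j\circ Y_j$ is holomorphic on $W_j$. By the remark following Proposition~\ref{P:model}, and since $r_{j-1}\geq\delta_{j-1}$,
\begin{equation}\label{E:ell}
 \ell_j=\log(\mu_j/\mu_{j-1})+O(1),\qquad\|\nabla\ell_j\|\lesssim1/\mu_j\qquad\text{on }W_j.
\end{equation}

\subsection{Making the logarithms global}
Let $\chi_j:=\chi\circ X_{j-1}$, where $\chi$ is a fixed cut-off function that equals $1$ near $0$ and has small support. By \eqref{E:gauge}, we may assume that $\supp\chi_j\subset\{\mu\leq a\delta_{j-1}/2\}$, and that $\chi_j=1$ on $\{\mu\leq a_1\delta_{j-1}\}$ for a constant $a_1\in(0,a)$.

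\begin{proposition}\label{P:glue}
For $1\leq j\leq N$ there is $g_j\in\hol(G_\nu)$ of the form $g_j=\chi_j\ell_j+\Rem_j$, where $|\Rem_j|\lesssim1$ and $\|\nabla\Rem_j\|\lesssim1/\mu_{j-1}$. Consequently
\begin{equation}\label{E:g}
 g_j=\log(\mu_j/\mu_{j-1})+O(1),\qquad\|\nabla g_j\|\lesssim1/\mu_j\qquad\text{on }G_\nu.
\end{equation}
\end{proposition}
\begin{proof}
For $0\leq j\leq N$ put
\[
 T_j:=\{x:\|x\|<(3+2^{-j})b,\ \re u>\varphi_\nu-\sigma a_1\delta_j\}.
\]
These sets decrease with $j$. Each is the intersection of a ball with a translate of $G_\nu$, and so is pseudoconvex. For $j\geq1$, both $T_j\cap\supp\chi_j$ and $T_{j-1}\cap\supp\dbar\chi_j$ lie in $W_j$. We construct, by induction on $j$, functions $\wt g_j=\chi_j\ell_j+\wt\Rem_j\in\hol(T_j)$ with
\begin{equation}\label{E:local}
 \|\nabla^l\wt\Rem_j\|\lesssim\mu_{j-1}^{-l}\quad\text{on }T_j,\qquad0\leq l\leq n+2.
\end{equation}

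Suppose this is done for all $i<j$. Where $\chi_i\neq1$ we have $\mu_i\approx\mu_{i-1}$. So \eqref{E:ell} gives $\wt g_i=\log(\mu_i/\mu_{i-1})+O(1)$ on $T_i$. Hence the holomorphic function
\[
 E:=\delta_{j-1}\exp\Big(-\sum\nolimits_{1\leq i<j}\wt g_i\Big)\quad\text{satisfies}\quad|E|\approx\delta_{j-1}/\mu_{j-1}\quad\text{on }T_{j-1}.
\]
For $j=1$ this holds with $E=1$.

We work in the coordinates $X=X_{j-1}$. The form $\omega:=\ell_j\dbar\chi_j$ is $\dbar$-closed on $T_{j-1}$. Its support lies in a fixed ball, and $Y_j$ maps that support into a fixed compact subset of $\Gamma^j$. So all derivatives of $\omega$ are uniformly bounded. Let $M$ be a large integer. Result~\ref{R:Ho} gives $w$ on $T_{j-1}$ with
\[
 \dbar w=E^{-M}\omega,\qquad\int|w|^2(1+\|X\|^2)^{-2}\lesssim1.
\]
Put $\wt\Rem_j:=-E^Mw$. Then $\dbar\wt\Rem_j=-\omega$, so $\wt g_j$ is holomorphic on $T_j$.

Let $x\in T_j$ and $R:=\mu_{j-1}(x)/\delta_{j-1}$, so that $1+\|X(x)\|\lesssim R$. By \eqref{E:normal}, the gradients of the rescaled function \eqref{E:resc}, with $(r,\delta)=(r_{j-1},\delta_{j-1})$, and of $\mu/\delta_{j-1}$ are $O((1+\|X\|)^{m+1})$. Also $\delta_j\leq\delta_{j-1}/2$. Therefore the ball of radius $cR^{-m-1}$ about $X(x)$ lies in $X(T_{j-1})$, and $\mu_{j-1}/\delta_{j-1}\approx R$ on it. On this ball the $L^2$-norm of $\wt\Rem_j$ is $O(R^{2-M})$, and $\omega$ vanishes unless $R\lesssim1$. By \eqref{E:interior},
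\[
 \|\nabla_X^l\wt\Rem_j(x)\|\lesssim R^{(m+1)(n+l)+2-M}\leq R^{-l}\qquad(l\leq n+2),
\]
if $M$ is large enough in terms of $m$ and $n$. Returning to the coordinates $x$ costs a factor of at most $\delta_{j-1}^{-l}$. This proves \eqref{E:local}.

Now let $\vartheta$ be a fixed cut-off function that equals $1$ on $B^n(0,2b)$ and is supported in $B^n(0,3b)$. On $\supp\dbar\vartheta$ we have $\chi_j=0$ and $\mu\gtrsim1$. By \eqref{E:local}, the form $\wt g_j\dbar\vartheta$ is bounded in $\smoo^{n+2}(G_\nu)$. Apply Result~\ref{R:Ko} on the fixed domain $G$ and transport the solution by $\Phi_\nu$. We get $w_j$, bounded in $\smoo^1(G_\nu)$, with $\dbar w_j=\wt g_j\dbar\vartheta$. Then $g_j:=\vartheta\wt g_j-w_j$ has the required form, and \eqref{E:g} follows from \eqref{E:ell}.
\end{proof}

\subsection{Univalence in the normal variable}
A \emph{vertical pair} consists of two points $x=(z,\zeta,u)$ and $x'=(z,\zeta,u')$ of $G_\nu$. For such a pair write
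\[
 \Df f:=f(x')-f(x),\qquad\rho_j:=\frac{|\Df u|}{\max(\mu_j(x),\mu_j(x'))}\leq2.
\]
As $G$ is smoothly bounded, $x$ and $x'$ can be joined in $G_\nu$ by a path of length $O(|\Df u|)$. If $\rho_j$ is small, then $\mu_j$ varies by at most a factor $2$ along this path. Therefore, for any vertical pair,
\begin{equation}\label{E:dagger}
 \|\nabla f\|\lesssim1/\mu_j\text{ on }G_\nu\ \text{ and }\ |\Df f|\lesssim1\quad\Longrightarrow\quad|\Df f|\lesssim\rho_j.
\end{equation}

\begin{proposition}\label{P:univ}
There are constants $\eps_1,\dots,\eps_N>0$ such that, for $0\leq j\leq N$, the function $f_j:=u+\sum_{1\leq i\leq j}\eps_ig_i$ satisfies $|\Df f_j|\gtrsim\rho_j$ for all vertical pairs.
\end{proposition}
\begin{proof}
This is clear for $j=0$. Suppose that $j<N$ and that $\eps_1,\dots,\eps_j$ have been chosen. Put $\kappa:=\kappa_{j+1}$. Put $\lambda:=1$ if $j=0$, and $\lambda:=\eps_j/A$ otherwise.
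\medskip

\noindent\textbf{Claim.} \emph{There are constants $0<a''<a'<a_1$ and $c_2>0$ such that, for vertical pairs,}
\begin{align}
 \Big|\Df f_j-\lambda\frac{\Df u}{\delta_j}\Big|&\leq\frac{\kappa\lambda}2\,\frac{|\Df u|}{\delta_j}&&\text{if }\mu(x),\mu(x')\leq a'\delta_j,\label{E:I}\\
 \dist\big(\Df f_j,(-\infty,0]\big)&\geq c_2&&\text{if }\mu(x)\leq a''\delta_j\text{ and }\mu(x')\geq a'\delta_j.\label{E:II}
\end{align}

If $j=0$, then \eqref{E:I} is trivial. If \eqref{E:II} failed for all $a''$ and $c_2$, we would find in the limit a point $(0,0,u')\in\Phi_\infty(\ov G)$ with $u'\leq-a'$. This contradicts \eqref{E:ray}.

Let $j\geq1$, and write $X_j(x)=(Z,\Xi,U)$ and $X_j(x')=(Z,\Xi,U')$. The gradient of $f_{j-1}+\eps_j\Rem_j$ is $O(1/\delta_{j-1})=o(1/\delta_j)$. So, for each fixed $R$, uniformly for pairs with $\mu(x),\mu(x')\leq R\delta_j$,
\begin{equation}\label{E:blow}
 \Df f_j=\eps_j\big(L_j(Z,U'+A)-L_j(Z,U+A)\big)+o(|U'-U|)\quad\text{as }\nu\to\infty.
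\end{equation}
Since $\partial_uL_j(0,A)=1/A$, this and \eqref{E:gauge} give \eqref{E:I} for small $a'$.

Each quotient $\mu_i/\mu_{i-1}$ is an increasing function of $\mu$. So if $\mu(x)\leq\delta_j$ and $\mu(x')\geq R\delta_j$ with $R\geq1$, then \eqref{E:g} gives $\re\Df f_j\geq\eps_j\log R-C$ for large $\nu$, with $C$ independent of $R$. Fix $R$ so that this lower bound exceeds $1$. If \eqref{E:II} failed for all $a''$ and $c_2$, there would be a sequence of pairs, with $\nu\to\infty$ and $\mu(x')\leq R\delta_j$, such that
\[
 X_j(x)\to0,\qquad X_j(x')\to(0,0,U^*),\qquad\dist(\Df f_j,(-\infty,0])\to0.
\]
Here $|U^*|\geq a'$, and $\re U^*\geq0$ by \eqref{E:star}. But by \eqref{E:blow}, $\Df f_j\to\eps_j\Log(1+U^*/A)$, which has positive real part. This proves the claim.
\medskip

Let $f_{j+1}=f_j+\eps g_{j+1}$, and order the pair so that $\mu(x)\leq\mu(x')$. One of the following cases occurs. The constants below are independent of $\eps$.
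\smallskip

\emph{Case 1: $\mu(x')\leq a'\delta_j$.} Then $\chi_{j+1}=1$ at both points, and the second components of $Y_{j+1}(x')$ and $Y_{j+1}(x)$ differ by $\Df u/\delta_j$. Lemma~\ref{L:cone} and Proposition~\ref{P:model}-$(b)$, applied with $\lambda/\eps$, give
\[
 \Big|\lambda\frac{\Df u}{\delta_j}+\eps\Df\ell_{j+1}\Big|\geq\kappa\lambda\frac{|\Df u|}{\delta_j}+c\eps\rho_{j+1}.
\]
Also $|\Df\Rem_{j+1}|\lesssim|\Df u|/\delta_j$. By \eqref{E:I}, $|\Df f_{j+1}|\geq c\eps\rho_{j+1}$ if $\eps$ is small.
\smallskip

\emph{Case 2: $\mu(x)\geq a''\delta_j$.} Then $\mu_{j+1}\approx\mu_j$ at both points. So $\rho_{j+1}\approx\rho_j$, and $|\Df g_{j+1}|\lesssim\rho_{j+1}$ by \eqref{E:g} and \eqref{E:dagger}. By the inductive hypothesis, $|\Df f_{j+1}|\geq(c-C\eps)\rho_{j+1}$.
\smallskip

\emph{Case 3: $\mu(x)\leq a''\delta_j$ and $\mu(x')\geq a'\delta_j$.} By \eqref{E:g}, $\Df g_{j+1}$ lies within a bounded distance of $[0,\infty)$. So \eqref{E:II} gives $|\Df f_{j+1}|\geq c_2-C\eps$, while $\rho_{j+1}\leq2$.
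\smallskip

Any sufficiently small $\eps_{j+1}=\eps$ therefore completes the induction.
\end{proof}

\subsection{The embeddings}
Let $q:=(0,0,d_\nu)$, $f:=f_N-f_N(q)$ and $\eps:=\min_j\eps_j$. By \eqref{E:g}, $|\im f|\lesssim1$. The functions $\log(\mu_j/\mu_{j-1})-\log(\delta_j/\delta_{j-1})$ are non-negative, are bounded at $q$, and have sum $\log(\mu_N/\delta_N)+O(1)$. Hence
\[
 \re f\geq\eps\log(\mu_N/\delta_N)-C\quad\text{on }G_\nu.
\]
Fix a constant $c_3>0$ with $c_3|\im f|<\pi$, and define
\[
 F_\nu(x):=\Big(e^{-f/\eps}\frac z{r_N},\ e^{-f/\eps}\frac\zeta{\sqrt{\delta_N}},\ e^{-c_3f}\Big).
\]
By \eqref{E:gauge}, these maps are uniformly bounded on $G_\nu$. The value $F_\nu(x)$ determines $f(x)$, then $(z,\zeta)$, and then $u$, by Proposition~\ref{P:univ}. So $F_\nu$ is injective.

In the coordinates $X_N$, the Jacobian determinant of $F_\nu$ at $q$ has modulus $c_3\delta_N|\partial_uf(q)|$. Letting $x'\to x=q$ in Proposition~\ref{P:univ}, we see that this is $\gtrsim1$. By \eqref{E:star} and $d_\nu\approx\delta_N$, the domain $X_N(G_\nu)$ contains a ball of fixed radius about $X_N(q)$. The corresponding subset of $G$ shrinks to $p$, so it lies in $\OM$. Lemma~\ref{L:crit}, applied to $F_\nu\circ\Phi_\nu|_\OM$, gives $s_\OM(q_\nu)\gtrsim1$.\qed

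\section{The proof of Theorem~\ref{T:point}-$(b)$ and $(c)$}\label{S:convex}

Here one logarithm suffices, but the tangential coordinates must also be corrected. Let $q=q_\nu\to p$, and use the coordinates $x=(y,u)$ of Lemma~\ref{L:ray}. Normalise the map $\Phi=(\wt y,\wt u)$ of Definition~\ref{D:cvx} so that $\Phi(0)=0$ and $\Phi'(0)=I$. Put $V_t:=\Phi^{-1}(B^n(0,t))$. Fix a small $b>0$, and let $\mathcal K$ be the convex domain $\Phi(G\cap V_{3b})$. We identify functions on $\mathcal K$ with functions on $G\cap V_{3b}$. By convexity, gradient bounds on $G\cap V_t$, $t\leq 3b$, imply Lipschitz bounds there.
\medskip

\noindent\textbf{Step 1.} \emph{Affine normalisation.} This step follows Frankel \cite{Fr} and Kim--Zhang \cite{KZ}, as does \cite{Bh}. Let $\xi_1\in\bdy\mathcal K$ be nearest to $\Phi(q)$, at distance $\delta$. Inductively, let $\xi_j$ be nearest to $\Phi(q)$ among the points of $\bdy\mathcal K$ in the complex affine subspace through $\Phi(q)$ orthogonal to $\xi_i-\Phi(q)$ for all $i<j$.

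An affine disc in $\ov{\mathcal K}$ centred at $0$ would lie in $\{\wt u=0\}\cap\bdy\mathcal K$, because $\re\wt u>0$ on $\mathcal K$. Both $(ii)$ and $(iii)$ exclude this. So all $\xi_j\to0$ as $\nu\to\infty$.

Let $Y_1,\dots,Y_n$ be the affine coordinates centred at $\Phi(q)$ in which the $\xi_j$ are the standard basis vectors. Then $\mathcal K$ contains the coordinate unit discs, and hence the set $\{\sum|Y_j|<1\}$. The tangent hyperplane at $\xi_j$ is tangent to the ball used to define $\xi_j$. So, for some $\sigma_j>0$,
\[
 X_j:=l_{\xi_j}/\sigma_j=1-Y_j-\sum\nolimits_{i<j}a_{ji}Y_i.
\]
As $\re X_j>0$ on $\mathcal K$, we have $|a_{ji}|\leq1$. Thus, in the coordinates $X=(X_1,\dots,X_n)$, the domain $\mathcal K$ contains a ball $\mathcal B$ of fixed radius about $X(q)=(1,\dots,1)$. The corresponding subset of $G$ shrinks to $p$.

The number $\sigma_j$ is the distance from $\Phi(q)$ to the tangent hyperplane at $\xi_j$, so $\delta=\sigma_1\leq\sigma_j\to0$. Also $l_{\xi_j}\to\wt u$, since the boundary is $\smoo^1$-smooth. Hence, for $j\geq2$,
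\begin{equation}\label{E:Lambda}
 X_j-1=b_j(X_1-1)+\Lambda_j\big(\wt y-\wt y(q)\big),\qquad|b_j|\leq2,
\end{equation}
where $\Lambda=(\Lambda_2,\dots,\Lambda_n)$ is linear and $\|\Lambda\|=o(1/\delta)$.
\medskip

\noindent\textbf{Step 2.} \emph{A support function that controls all the $X_j$.} If $p$ has property $(iii)$, put $S:=l_{\xi_1}$ and $M:=0$. Otherwise let $S:=S_{\xi_1}$ be given by Result~\ref{R:DF}, and put $M:=2n+4$. In both cases $\re S\geq0$ on $\mathcal K$ and $S(q)=O(\delta)$. Moreover $S$ converges to a holomorphic function $S_\infty$ with $dS_\infty(0)=du$, whose only zero on $\ov{\mathcal K}$ is $0$. For a small constant $\kappa>0$ put
\[
 T:=\delta\sum\nolimits_{j=1}^n(1+X_j)^{1/2},\qquad h:=S+\kappa T\,(1+S/\sqrt\delta)^{-M}.
\]
On $\mathcal K$ we have $|\arg T|\leq\pi/4$, $|T|\approx\delta(1+\|X\|)^{1/2}\lesssim\sqrt\delta$, and $\|\nabla T\|\lesssim1$. So $h\to S_\infty$ uniformly, and $\|\nabla(h-S)\|\leq C\kappa$.

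Where $|S|\leq c\sqrt\delta$, with $c$ depending only on $M$, we have $\re h\geq c'\kappa|T|$. Elsewhere $|h-S|\leq C\kappa|S|$ and $|S|\gtrsim|T|$. These constants are independent of $\kappa$. Let $\eta>0$ be a small constant, with $\eta\leq\pi/8$ and $C_0\eta\leq1/2$. We can then fix $\kappa$ so that on $\mathcal K$
\begin{equation}\label{E:h}
 |\arg h|\leq\tfrac\pi2+\eta,\quad\|\nabla(h-S)\|\leq\eta,\quad|h|\gtrsim\delta(1+\|X\|)^{1/2},\quad|h(q)|\approx\delta.
\end{equation}

Let $\mathcal S:=\ov{V_{2b}}\setminus V_b$. On $G\cap\mathcal S$ we have $|S|,|h|\gtrsim1$. Under $(iii)$, the limit $\wt u$ of $\sigma_j+l_{\xi_j}=\sigma_j(1+X_j)$ omits $(-\infty,0]$ on $\ov G\cap\mathcal S$. So $\Log h$ is holomorphic and uniformly bounded on a fixed neighbourhood of $\ov G\cap\mathcal S$. In the other case, on $G\cap\mathcal S$, the derivatives of order $l$ of $T$ are $O(\delta^{-l})$ and those of $(1+S/\sqrt\delta)^{-M}$ are $O(\delta^{M/2})$. So in both cases $\Log h$ is bounded in $\smoo^{n+2}(G\cap\mathcal S)$.
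\medskip

\noindent\textbf{Step 3.} \emph{Global functions.} Let $\chi$ be a fixed cut-off function that equals $1$ on $V_b$ and is supported in $V_{2b}$. We solve, in turn,
\begin{align*}
 \dbar\Rem&=-(\Log h)\,\dbar\chi,&&\text{and put}\quad g:=\chi\Log h+\Rem;\\
 \dbar w&=e^{-2g}(\wt y-y)\,\dbar\chi,&&\text{and put}\quad r:=\chi(\wt y-y)-e^{2g}w.
\end{align*}
In case $(b)$ we use Result~\ref{R:Ko} in the Banach algebra $W^{n+2}(G)$. In case $(c)$ we use Result~\ref{R:Ho} and \eqref{E:interior} on two fixed Stein neighbourhoods of $\ov G$, the second relatively compact in the first. In both cases $\Rem$ and $w$ are uniformly bounded and uniformly Lipschitz on $\ov G$, and we may take $\Rem(0)=0$.

The maps $g$ and $r$ are holomorphic on $G$, and $|\im g|\leq C$, $\re g\leq C$. For each fixed $t>0$, the function $g$ is uniformly bounded and Lipschitz on $G\setminus V_t$. On $G\cap V_b$ we have $r=\wt y-y-h^2e^{2\Rem}w$. So $r$ is uniformly bounded and Lipschitz on $G$. As $\eta$ is small, we can also fix $a'\in(0,b)$ such that both $r$ and $h-u$ have Lipschitz constant at most $1/8$ on $G\cap V_{a'}$.
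\medskip

\noindent\textbf{Step 4.} \emph{If $\eps>0$ is a small constant and $f:=u+\eps g$, then for $x=(y,u)$ and $x'=(y',u')$ in $G$,}
\begin{equation}\label{E:level}
 f(x)=f(x')\quad\Longrightarrow\quad\|x-x'\|\leq C\|y-y'\|,
\end{equation}
\emph{and one can take $C=2$ if $x,x'\in V_{a'}$.}

By \eqref{E:ray}, the set $\ov G\setminus V_{a'}$ has a positive distance $3c_4$ from $\{0\}\times(-\infty,0]$. Fix $a''<a'$ with $V_{a''}\subset B^n(0,c_4)$. Suppose $f(x)=f(x')$.

If $x,x'\in V_{a'}$, write $f=(h+\eps\Log h)+(u-h+\eps\Rem)$. The second summand has Lipschitz constant at most $1/6$. By \eqref{E:h} and Lemma~\ref{L:sector}, the increment of the first has modulus at least $|h(x)-h(x')|/2$. So $|h(x)-h(x')|\leq\|x-x'\|/3$, and hence $|u-u'|\leq\|x-x'\|/2$.

If $x,x'\notin V_{a''}$, then $|u-u'|=\eps|g(x)-g(x')|\leq\|x-x'\|/2$ as well.

There remains, up to symmetry, the case $x\in V_{a''}$, $x'\notin V_{a'}$. Then $u'-u=\eps(g(x)-g(x'))$ lies within $C\eps\leq c_4$ of $(-\infty,0]$. This forces $\|y-y'\|\geq c_4$, and \eqref{E:level} is proved.
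\medskip

\noindent\textbf{Step 5.} \emph{The embeddings.} Put $E:=e^{f/\eps}$, which equals $he^{u/\eps+\Rem}$ on $G\cap V_b$. Fix $a_*\leq a'$ such that $|\arg E|\leq3\pi/4$ on $G\cap V_{a_*}$. On $G\setminus V_{a_*}$ we have $|E|\gtrsim1$. For a large constant $K$ put
\[
 y^\sharp:=(1+KE)\,y+r.
\]
The map $(y^\sharp,f)$ is injective on $G$. Indeed, if it takes the same value at $x$ and $x'$, then $E(x)=E(x')$ and
\[
 |1+KE(x)|\,\|y-y'\|=\|r(x)-r(x')\|.
\]
If both points lie in $V_{a_*}$, then $|1+KE|\geq1/2$, while the right side is at most $\|y-y'\|/4$. Otherwise $|1+KE|\geq cK-1$, while the right side is at most $C\|y-y'\|$. For large $K$ we get $y=y'$ in both cases, and so $x=x'$ by \eqref{E:level}.

Let $f^*:=f-f(q)$, fix a constant $c_5>0$ with $c_5|\im f^*|<\pi$, and define the injective maps
\[
 F_\nu:=\Big(e^{-2f^*/\eps}\,\Lambda\big(y^\sharp-y^\sharp(q)\big),\ e^{-c_5f^*}\Big).
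\]
On $G\cap V_b$ we have $y^\sharp=\wt y+h\psi$, where $\psi$ and its gradient are uniformly bounded. By \eqref{E:Lambda} and \eqref{E:h}, on this set
\[
 \|\Lambda(y^\sharp-y^\sharp(q))\|\lesssim1+\|X\|+|h|/\delta\lesssim|E/\delta|^2.
\]
On $G\setminus V_b$ the left side is $O(1/\delta)$ and $|E|\approx1$, so the same bound holds. Since $|E|\gtrsim\delta\approx|E(q)|$ on $G$, the maps $F_\nu$ are uniformly bounded.

We compute differentials at $q$ in the coordinates $X$. As $\mathcal B$ shrinks to $p$, we have $dx=o(1)$. As $h$ maps $\mathcal B$ into a sector and $|h(q)|\approx\delta$, Schwarz's lemma gives $dh=O(\delta)$. So the rows of $F_\nu'(q)$ are bounded, and up to $o(1)$ they are
\[
 dX_j-b_j\,dX_1\quad(2\leq j\leq n)\qquad\text{and}\qquad-c_5\eps\,dh/h(q).
\]
The determinant of these rows is, up to sign, the value of the last one on the vector $(1,b_2,\dots,b_n)$. This vector is $(1+o(1))\,\delta\,\partial/\partial\wt u$, and $|(\partial h/\partial\wt u)(q)|\geq1/2$. So $|\det F_\nu'(q)|\gtrsim1$, and Lemma~\ref{L:crit} gives $s_\OM(q_\nu)\gtrsim1$.\qed

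\section{The proofs of Theorems~\ref{T:C2} and~\ref{T:global}}\label{S:global}

Affine maps show that $s_D(q)\geq\dist(q,\bdy D)/\operatorname{diam}D$. By compactness, it therefore suffices to prove that $\liminf_{q\to p}s_D(q)>0$ for each $p\in\bdy D$. For Theorem~\ref{T:global}-$(a)$, this is Theorem~\ref{T:point} with $\OM=G=D$. Theorem~\ref{T:C2} is the case $n=2$, in which the condition on the eigenvalues is vacuous.

For Theorem~\ref{T:global}-$(b)$ we must show that $\ov D$ has a basis of Stein neighbourhoods. The domain $D$ is locally pseudoconvex, hence pseudoconvex. Let $p\in\bdy D$, and let $\wt u$ and $V_b$ be as in Section~\ref{S:convex}. For $t>0$ define
\[
 \phi_t:=\max\big(-\re\sqrt{\wt u+t},\,-c\big)\ \text{ in }V_b,\qquad\phi_t:=-c\ \text{ outside }V_b.
\]
If $c>0$ is small, independently of $t$, then $\phi_t$ is continuous and plurisubharmonic in a neighbourhood of $\ov D$. As $t\to0$ these functions converge uniformly on $\bdy D$ to a function with a strict maximum at $p$.

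Thus every point of $\bdy D$ is a peak point for the uniform limits of functions plurisubharmonic near $\bdy D$. By Sibony \cite[\S1]{Si87}, such a compact set is B-regular; equivalently, it has Catlin's property (P). Harrington \cite{Ha} proved that the closure of a bounded pseudoconvex domain with $\smoo^1$-smooth boundary and property (P) has a basis of Stein neighbourhoods. So Theorem~\ref{T:point}-$(c)$ applies at every boundary point.\qed

\section{A few questions}\label{S:ques}

The support functions of Section~\ref{S:convex} must stay away from zero outside a small neighbourhood of $p$. This is impossible when the boundary contains an analytic disc through $p$, and our method does not decide the following.

\begin{question}
Is a smoothly bounded domain holomorphic homogeneous regular as soon as all its boundary points are convexifiable?
\end{question}

The proof of Proposition~\ref{P:model} uses the Riemann mapping theorem, and so is limited to one degenerate direction. The domain \eqref{E:FR} shows that some hypothesis is needed when there are more.

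\begin{question}
Is every smoothly bounded pseudoconvex domain of finite type whose Levi form is locally diagonalisable holomorphic homogeneous regular?
\end{question}

\end{document}
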